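# Van der Geer's conjecture on the rank of the Cartier operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove van der Geer's conjecture that a curve in characteristic $p$ whose Cartier operator has rank $m$ has genus at most $pm+p(p-1)/2$. We prove the analogous bound for every power of the Cartier operator, and a strictly stronger bound when $p$ is odd and $m\ge1$. In odd characteristic, equality holds only for Hermitian curves. For hyperelliptic curves in odd characteristic we prove $g\le \frac{2p}{p+1}m+\frac{p-1}{2}$, and this bound is attained for infinitely many genera.

## 1. Introduction

Let $X$ be a smooth connected projective curve of genus $g$ over an algebraically closed field $k$ of characteristic $p>0$. The Cartier operator $\mathcal C$ on $H^0(X,\Omega^1_X)$ is dual to Frobenius on $H^1(X,\mathcal O_X)$. Its rank $m$ is the rank of the Hasse–Witt matrix, and $a=g-m$ is the $a$-number of $X$. The curve is superspecial when $m=0$.

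### Previous results

Ekedahl [Ek] proved that $m=0$ implies $g\le p(p-1)/2$. Re [Re] proved that for every $m$
$$g\le pm+(m+1)\frac{p(p-1)}2,$$
and that $\mathcal C^n=0$ implies $g\le p^n(p^n-1)/2$. Van der Geer [vdG, §14] conjectured that every curve satisfies
$$g\le pm+\frac{p(p-1)}2,\qquad\text{equivalently}\qquad a\le\frac{p-1}{p}\,g+\frac{p-1}{2}. \tag{$*$}$$
Zhou [Zh] had proved $(*)$ for $m=1$, and for $m=2$ if $|pR|$ is base point free for some point $R$. To my knowledge, Re's inequality has remained the best bound valid for all $m$.

For hyperelliptic curves with $p$ odd, Ekedahl proved that $m=0$ implies $g\le (p-1)/2$. Elkin [El] proved $m\ge2\lfloor g/p\rfloor$, and Garton, Thunder and Weir [GTW] studied the case $p=3$ in detail. Frei [Fr] proved that $m=1$ implies $g<p$. She raised the problem of also excluding $g=p-1$ for $p>3$ and $g=p-2$ for $p>5$.

### New results

**Theorem A.** *Let $n\ge1$ and $q=p^n$, and let $m$ be the rank of $\mathcal C^n$ on $H^0(X,\Omega^1_X)$.*

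1. *We have $g\le qm+\dfrac{q(q-1)}2$.*
2. *If $p$ is odd and $m\ge1$, then $g\le qm+\dfrac{(q-1)(q-2)}2$.*

For $n=1$, part (1) is the conjecture $(*)$. Part (2) improves on the conjecture, and on Zhou's theorem already for $m=1$. I do not claim that part (2) is optimal.

For $q=2$, part (1) is attained for every $m$ by the curve $y^2+y=x^{4m+3}$, whose regular forms have basis $x^i\,dx$, $0\le i\le 2m$.

**Theorem B.** *In the notation of Theorem A, suppose that $p$ is odd or $m=0$. Then $g=qm+q(q-1)/2$ if and only if $X$ is isomorphic to the Hermitian curve $X_0^{q+1}+X_1^{q+1}+X_2^{q+1}=0$.*

Rück and Stichtenoth [RS] characterized the Hermitian curve as the only $\mathbb F_{q^2}$-maximal curve of genus $q(q-1)/2$. Together with [Ek], this covers the case $n=1$, $m=0$. Maximal curves satisfy $\mathcal C^n=0$ [GT], and Theorem B needs only this weaker hypothesis.

**Theorem C.** *Let $p$ be odd, let $X$ be hyperelliptic, and let $m=g-a$ be the rank of $\mathcal C$. Write $g=ps+e$ with $0\le e<p$. Then*
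$$a\le \frac{p-1}{2}\,s+\min\Big(e,\frac{p-1}2\Big),\qquad\text{and hence}\qquad g\le\frac{2p}{p+1}\,m+\frac{p-1}2 .$$
*Both bounds are attained whenever $g\equiv (p-1)/2 \pmod p$.*

The second bound replaces Elkin's slope $p/2$ by the optimal slope $2p/(p+1)$, which is smaller for $p\ge5$. For $m=1$ it gives $g\le(p+1)/2$, which excludes both $g=p-1$ for $p>3$ and $g=p-2$ for $p>5$.

### Method

Kudo and Harashita [KH, §3.1 and Appendix B] compute Frobenius on a complete intersection $V(f_1,\dots,f_r)$ by passing through the thickening $V(f_1^p,\dots,f_r^p)$. Degeneracy of the Hasse–Witt matrix becomes a system of conditions on coefficients, which they solve by computer in genus $4$.

Our argument resembles this one dimension lower, in that it involves a general divisor $D\subset X$ and its thickening $qD$. The linear systems $|pD|$ are also the setting of [Re] and [Zh]. There are two new steps.

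* Once $\deg D\ge m$, the rank condition forces the whole spaces $H^0(\mathcal O_X(qD))$ and $H^0(\Omega^1_X(-qD))$ to be orthogonal over the field of $q$-th powers (Proposition 2).
* This orthogonality, combined with semistability of Frobenius direct images, makes a certain sequence of ranks strictly decreasing (Proposition 3).

No computer calculation is used.

## 2. Set-up

In §§2–5, $q=p^n$ and $T=\mathcal C^n$. Put $I=T(H^0(X,\Omega^1_X))$ and $m=\dim I$. Let $K=k(X)$, and let $\Omega_K$ be the space of rational differentials. We write $L(D)=H^0(\mathcal O_X(D))$ and $\ell(D)=\dim L(D)$. "Almost all" means all but finitely many.

### The Cartier pairing

For a local parameter $t=t_P$ at a point $P$, the operator $T$ extracts coefficients:
$$T\Big(\sum_i c_it^i\,dt\Big)=\sum_j c_{qj+q-1}^{1/q}\,t^j\,dt .$$
It is additive, and for $u\in K$, $\omega\in\Omega_K$ and $e\in\mathbb Z$ it satisfies
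$$T(u^q\omega)=u\,T(\omega),\qquad \operatorname{Res}_P\omega=(\operatorname{Res}_PT\omega)^q, \tag{2.1}$$
$$\operatorname{ord}_P\omega\ge qe\ \Longrightarrow\ \operatorname{ord}_PT\omega\ge e. \tag{2.2}$$

Both $K$ and $\Omega_K$ have dimension $q$ over the subfield $K^q$ of $q$-th powers. Fix $0\ne\theta\in\Omega_K$ and define
$$\langle f,\omega\rangle=\big(T(f\omega)/\theta\big)^q\in K^q\qquad(f\in K,\ \omega\in\Omega_K).$$
This pairing is $K^q$-bilinear. It is perfect, because $T\neq0$ on $\Omega_K$ and $\dim_K\Omega_K=1$.

### Ranks and jets

Let $W$ be a finite-dimensional $k$-subspace of $K$ or of $\Omega_K$. Write $\operatorname{rk}W$ for the dimension over $K^q$ of its $K^q$-span.

Let $M_P$ denote $\mathcal O_P$ or $\Omega^1_{X,P}$ respectively. It is free of rank $q$ over the discrete valuation ring $\mathcal O'_P=\{u^q:u\in\mathcal O_P\}$. Its reduction modulo the maximal ideal of $\mathcal O'_P$ is $M_P/t^qM_P$.

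**Lemma 1.**

(i) *For almost all $P$, we have $W\subset M_P$, and the image of $W$ in $M_P/t^qM_P$ has dimension $\operatorname{rk}W$.*

(ii) *Let $P$ be any point with these two properties, and let $w_1,\dots,w_r\in W$ map to a basis of the image. Then every $w\in W\cap t^qM_P$ can be written as $w=\sum u_i^qw_i$ with $u_i\in t\mathcal O_P$.*

*Proof.* (i) Choose inside $W$ a basis of its $K^q$-span, and extend it to a $K^q$-basis of $K$ or $\Omega_K$. For almost all $P$ this is an $\mathcal O'_P$-basis of $M_P$, and $W\subset M_P$. At such a point the chosen elements of $W$ map to a basis of the image of $W$.

(ii) By Nakayama's lemma, $w_1,\dots,w_r$ extend to an $\mathcal O'_P$-basis of $M_P$. In particular they are independent over $K^q$. Since $r=\operatorname{rk}W$, their $K^q$-span contains $W$, so only the first $r$ coordinates of $w$ can be nonzero. These coordinates lie in $t^q\mathcal O'_P$ because $w\in t^qM_P$. ∎

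### General divisors

For an effective divisor $D$ put
$$V(D)=H^0(X,\Omega^1_X(-qD)),$$
and let $I(-D)$ be the space of forms in $I$ that vanish on $D$. Let $v_j$ be the minimum of $\dim V(D)$ over effective divisors of degree $j$. Then $v_0=g$, and $v_j=0$ for $j\ge g$. Put
$$r_j=v_j-v_{j+1}.$$

Let $N=g+3$. Consider the $N$-tuples of distinct points of $X$ such that every sum $D$ over a subset of the tuple satisfies
$$\dim V(D)=v_{\deg D},\qquad \dim I(-D)=\max(m-\deg D,\,0).$$
By semicontinuity these tuples form a dense open subset of $X^N$. Call a divisor *general* if it is the sum over a subset of such a tuple.

A general divisor is reduced, and its effective subdivisors are general. If $D$ is general and $\deg D<N$, then $D+P$ is general for almost all $P$, as one sees by varying an unused entry of the tuple. Lemma 1(i) therefore gives
$$\operatorname{rk}V(D)=r_j\qquad\text{for $D$ general of degree } j<N. \tag{2.3}$$
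Since $V(D+P)\subset V(D)$, it follows that
$$q\ge r_0\ge r_1\ge\cdots\ge0,\qquad g=\sum_{j\ge0}r_j. \tag{2.4}$$
For $q=p$ this monotonicity is [Re, Lemma 3.1]. Finally, Riemann–Roch gives
$$\ell(qD)=1+\sum_{i<j}(q-r_i)\qquad\text{for $D$ general of degree } j. \tag{2.5}$$

## 3. Proof of the conjecture

**Proposition 2.** *Let $D$ be general of degree $j\ge m$. Then $T(f\omega)=0$ for all $f\in L(qD)$ and all $\omega\in V(D)$.*

*Proof.* The form $f\omega$ is regular, so $T(f\omega)\in I$. Since $I(-D)=0$, it suffices to show that $T(f\omega)$ vanishes at each point $P$ of $D$.

Write $D=S+P$. The image of $V(S)$ in $\Omega^1_{X,P}/t^q\Omega^1_{X,P}$ has dimension $v_{j-1}-v_j$, which equals $\operatorname{rk}V(S)$ by (2.3). Lemma 1(ii) gives
$$\omega=\sum_i u_i^q\,\omega_i,\qquad \omega_i\in V(S),\quad u_i\in t\mathcal O_P .$$

Each $f\omega_i$ is regular away from $P$ and has a pole of order at most $q$ at $P$. By (2.2), $T(f\omega_i)$ is regular away from $P$ and has at most a simple pole at $P$. By the residue theorem it is regular at $P$ as well. Hence
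$$T(f\omega)=\sum_i u_i\,T(f\omega_i)$$
vanishes at $P$. ∎

Take $\deg D=m$ and $f=1$. Then $V(D)$ lies in the $K^q$-hyperplane orthogonal to $1$, so
$$r_m\le q-1. \tag{3.1}$$

We now use the following theorem.

**Theorem (Mehta–Pauly [MP]).** *On a smooth projective curve of genus at least $2$ over an algebraically closed field of characteristic $p$, the direct image of a semistable vector bundle under the relative Frobenius morphism is semistable.*

**Proposition 3.** *If $j\ge\max(m,1)$ and $r_j>0$, then $r_j<r_{j-1}$.*

*Proof.* Suppose that $r_j=r_{j-1}=r>0$. Then $1\le j<g$, so $g\ge2$. By (2.4) and (3.1) we have $r<q$. Put $s=q-r$, so that $0<s<q$.

Fix a general divisor $S$ of degree $j-1$. Let $E\subset\Omega_K$ be the $K^q$-span of $V(S)$, and let $U=E^\perp\subset K$. Their dimensions over $K^q$ are $r$ and $s$.

Let $P$ be any point for which $S+P$ is general. The subspace $V(S+P)\subset V(S)$ has rank $r_j=r$, so it also spans $E$. Proposition 2 gives
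$$L(qS)\subset L(qS+qP)\subset U. \tag{3.2}$$
The space $U$ does not depend on $P$.

Let $\pi:X\to X'$ be the $n$-fold relative Frobenius, which corresponds to $K^q\subset K$. Put $P'=\pi(P)$, so that $\pi^*P'=qP$. The bundle $\mathcal F=\pi_*\mathcal O_X(qS)$ has rank $q$ and generic fibre $K$. It is semistable, by the Mehta–Pauly theorem applied $n$ times.

Let $\mathcal G\subset\mathcal F$ be the saturated subsheaf with generic fibre $U$. It has rank $s$. By (3.2) and the projection formula,
$$H^0(\mathcal G)=H^0(\mathcal F)=L(qS),\qquad H^0(\mathcal G(P'))=L(qS+qP).$$
So (2.5) gives
$$h^0(\mathcal G(P'))-h^0(\mathcal G)=q-r_{j-1}=s=\chi(\mathcal G(P'))-\chi(\mathcal G).$$
Therefore $h^1(\mathcal G(P'))=h^1(\mathcal G)$. By Serre duality, every global section of $\mathcal G^\vee\otimes\Omega^1_{X'}$ vanishes at $P'$. This holds for infinitely many $P'$, so $h^1(\mathcal G)=0$.

Semistability says that $\chi(\mathcal G)/s\le\chi(\mathcal F)/q$. Hence
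$$\ell(qS)=h^0(\mathcal G)=\chi(\mathcal G)\le\frac sq\,\chi(\mathcal F)\le\frac sq\,\ell(qS).$$
This is impossible, since $\ell(qS)\ge1$ and $s<q$. ∎

**Proof of Theorem A(1).** We have $r_j\le q$ for $j<m$. By Proposition 3, the sequence $r_m,r_{m+1},\dots$ decreases strictly until it reaches $0$. So (2.4) gives
$$g\le qm+\frac{r_m(r_m+1)}2. \tag{3.3}$$
Now apply (3.1). ∎

## 4. The stronger bound in odd characteristic

Call $f\in K$ *pure* if $f\in K^q+\mathcal O_P$ for every point $P$. Pure functions form a $k$-vector space. All exponents occurring in the polar parts of a pure function are divisible by $q$.

**Lemma 4.** *Let $S$ be general of degree $m$, and let $(u_P)_{P\in X}$ be elements of $K$, almost all zero. Then there are constants $c_P$, zero for $P$ outside $S$, and a pure function $\varphi$ such that*
$$\varphi-(u_P+c_Pt_P^{-1})^q\in\mathcal O_P\qquad\text{for all }P.$$

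*Proof.* Since $I(-S)=0$, the $m$ functionals $\eta\mapsto\operatorname{Res}_P(t_P^{-1}\eta)$, for $P$ in $S$, form a basis of the dual of $I$. So we can choose the $c_P$ such that the elements $w_P=u_P+c_Pt_P^{-1}$ satisfy $\sum_P\operatorname{Res}_P(w_P\eta)=0$ for all $\eta\in I$.

By (2.1), every regular form $\omega$ then satisfies
$$\sum_P\operatorname{Res}_P(w_P^q\,\omega)=\Big(\sum_P\operatorname{Res}_P(w_P\,T\omega)\Big)^q=0 .$$
By Serre duality, some rational function $\varphi$ has the same polar part as $w_P^q$ at every $P$. ∎

**Lemma 5.** *Let $D$ be general of degree $m+1$, and suppose $\ell(qD)=2$. Let $f\in L(qD)$ be nonconstant. Then $f$ has polar divisor $qD$, it is not a $p$-th power, and both $f$ and $f^2$ are pure.*

*Proof.* For $P$ in $D$, apply Lemma 4 with $S=D-P$, with $u_P=t_P^{-1}$, and with $u_Q=0$ for $Q\ne P$. This gives a pure function in $L(qD)$ with a pole of order $q$ at $P$. Together with $1$ it spans $L(qD)$. So every element of $L(qD)$ is pure, and $f$ has polar divisor $qD$.

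If $f=h^p$, then $1,h,h^2$ are independent elements of $L(qD)$, which is impossible.

At each $P$ in $D$ write $f=w_P^q+e_P$ with $w_P\in t_P^{-1}\mathcal O_P$ and $e_P\in\mathcal O_P$. Then $f^2-w_P^{2q}$ has a pole of order at most $q$ at $P$. Apply Lemma 4 with any $S\le D$ of degree $m$, with $u_P=w_P^2$ on $D$, and with $u_P=0$ elsewhere. We obtain a pure $\varphi$ with $f^2-\varphi\in L(qD)$. Hence $f^2$ is pure. ∎

**Proof of Theorem A(2).** By (3.1) and (3.3), it suffices to rule out $r_m=q-1$. Suppose that $r_m=q-1$. Since $m\ge1$, Proposition 3 gives $r_{m-1}=q$, and therefore $r_0=\dots=r_{m-1}=q$. By (2.5), a general divisor $D$ has
$$\ell(qD)=1\ \text{ if }\deg D=m,\qquad \ell(qD)=2\ \text{ if }\deg D=m+1.$$

Choose a general divisor $D_1$ of degree $m+1$ and a nonconstant $f_1\in L(qD_1)$. By Lemma 5, the functions $1$ and $f_1$ are independent over $K^q$. By Lemma 1(i) we can choose $P_1$ such that $D=D_1+P_1$ is general and $f_1-f_1(P_1)$ vanishes to order less than $q$ at $P_1$. After subtracting a constant from $f_1$, we have
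$$0<\operatorname{ord}_{P_1}f_1<q. \tag{4.1}$$

Since $m\ge1$, the divisor $D_1$ contains two distinct points $P_2$ and $P_3$. For $i=2,3$ choose a nonconstant $f_i\in L(q(D-P_i))$. By Lemma 5, for $i=1,2,3$ the polar part of $f_i$ at each point $P\neq P_i$ of $D$ is a nonzero multiple of $t_P^{-q}$.

So there are $\alpha,\beta\in k^\times$ such that $f_3-\alpha f_1-\beta f_2$ is regular at $P_1$ and $P_2$. This function lies in $L(q(D-P_1-P_2))=k$. After subtracting a constant from $f_3$, we have $f_3=\alpha f_1+\beta f_2$. By Lemma 5,
$$2\alpha\beta\, f_1f_2=f_3^2-\alpha^2f_1^2-\beta^2f_2^2$$
is pure. As $p$ is odd, $f_1f_2$ is pure. But by (4.1) it has a pole at $P_1$ of order strictly between $0$ and $q$. This is a contradiction. ∎

## 5. The case of equality

We prove Theorem B.

### The Hermitian curve attains the bound

This is well known, and the coefficient method of [KH] gives a short check. Put $H=X_0^{q+1}+X_1^{q+1}+X_2^{q+1}$. The curve $H=0$ has genus $q(q-1)/2$.

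The $q$-power Frobenius on $H^1(\mathcal O_X)\cong H^2(\mathbb P^2,\mathcal O(-q-1))$ is $\xi\mapsto H^{q-1}\xi^q$. Its matrix entries are the coefficients in $H^{q-1}$ of the monomials $\prod_i X_i^{qb_i-c_i}$, where $b_i,c_i\ge1$ and $\sum b_i=\sum c_i=q+1$. A nonzero entry requires $q+1$ to divide each of the three positive integers $b_i+c_i$. Their sum is $2(q+1)$, so this is impossible. Thus $m=0$.

### Uniqueness

Suppose that $g=qm+q(q-1)/2$. If $p$ is odd, Theorem A(2) forces $m=0$. So in all cases of Theorem B we have $m=0$.

If $q=2$, then $X$ is the unique supersingular elliptic curve in characteristic $2$, which is the Fermat cubic. Assume from now on that $q\ge3$.

Equality in the proof of Theorem A(1) forces $r_j=q-1-j$ for $0\le j\le q-1$. By (2.5),
$$\ell(qD)=2,\ 4,\ 7\qquad\text{for $D$ general of degree }1,\ 2,\ 3\text{ respectively}. \tag{5.1}$$
For each general point $R$ choose a nonconstant $f_R\in L(qR)$. By Lemma 5 it has polar divisor $qR$, and $K/k(f_R)$ is separable. The map $R\mapsto[qR]\in\operatorname{Pic}X$ has finite fibres, because $g\ge1$ and the Jacobian has finitely many $q$-torsion points.

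**Step 1: a birational model on a quadric.** Fix a general divisor $P+Q$ with $qP\not\sim qQ$. Put $x=f_P$, $y=f_Q$ and $M=qP+qQ$.

A linear relation among $1,x,y,xy$ would make $x$ a fractional linear function of $y$, giving $qP\sim qQ$. So by (5.1) these four functions form a basis of $L(M)$. They define a morphism $\phi:X\to\mathbb P^3$ whose image $Y$ lies on the smooth quadric $\Sigma=\mathbb P^1\times\mathbb P^1$.

For almost all $R$, the map
$$L(M)\oplus L(M)\to L(M+qR),\qquad(u,w)\mapsto u-wf_R,$$
goes from a space of dimension $8$ to one of dimension $7$. Hence $f_R=u/w$ with $u,w\in L(M)$ linearly independent.

In particular $f_R\in k(Y)$. Since $R$ is the only pole of $f_R$, it is the only point in its fibre over the normalization of $Y$. This holds for almost all $R$, and $K/k(Y)$ is separable because $x\in k(Y)$. So $X\to Y$ is birational.

**Step 2: a smooth plane model.** Let $\Lambda_R\subset\mathbb P^3$ be the line $u=w=0$. The scheme-theoretic preimage $E_R=\phi^{-1}(\Lambda_R)$ is the fixed divisor of the pencil spanned by $u$ and $w$. So $E_R\sim M-qR$ and $\deg E_R=q$.

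If $\Lambda_R\subset\Sigma$, then $E_R$ is a fibre of $x$ or of $y$. Also, only finitely many effective divisors of degree $q$ are supported over the singular points of $Y$. The divisors $E_R$ lie in infinitely many classes. We may therefore choose $R$ such that $\Lambda_R\not\subset\Sigma$ and $E_R$ contains a point $A$ with $\phi(A)$ smooth on $Y$.

The scheme $Z=\Lambda_R\cap\Sigma$ has length $2$, and $E_R=\phi^{-1}(Z)$. Over a neighbourhood of $\phi(A)$ the map $\phi$ is a closed immersion. So the part of $E_R$ over $\phi(A)$ has degree at most the length of $Z$ at $\phi(A)$. Since $\deg E_R=q\ge3$, the scheme $Z$ consists of two reduced points $\phi(A)$ and $z$, and $\deg\phi^{-1}(z)=q-1$.

Projection from $z$ is an open immersion on the complement in $\Sigma$ of the two lines through $z$. It therefore maps $X$ birationally onto a plane curve of degree $2q-(q-1)=q+1$. That curve has arithmetic genus $q(q-1)/2=g$, so it is smooth. We identify $X$ with it.

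**Step 3: collinear divisors.** We claim that an effective divisor $E$ on $X$ with $\deg E\ge q$ and $\ell(E)\ge\deg E-q+2$ is contained, as a scheme, in a line.

Let $h_E$ be the Hilbert function of $E\subset\mathbb P^2$. By adjunction and Riemann–Roch,
$$\ell(E)=\deg E+1-h_E(q-2).$$
The function $h_E$ increases strictly until it reaches $\deg E$. If $E$ is not contained in a line, then $h_E(1)=3$, and so $h_E(q-2)\ge q$. This proves the claim.

In particular, for almost all $R$ some line meets $X$ at $R$ with multiplicity at least $q$.

**Step 4: the equation.** Smooth plane curves of degree $q+1$ with this property are known to be Hermitian; see [Pa], [He], [Ho]. We include a proof.

Let $\xi_i=X_i/X_0\in K$. By Step 3 and Lemma 1(i), the functions $\xi_0,\xi_1,\xi_2$ are dependent over $K^q$, say $\sum z_i^q\xi_i=0$. Differentiating gives $\sum z_i^q\,d\xi_i=0$. So $(z_0^q:z_1^q:z_2^q)$ is the Gauss map of $X$.

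The Gauss map pulls $\mathcal O(1)$ back to $\mathcal O_X(q)$. Hence the morphism $(z_0:z_1:z_2)$ pulls $\mathcal O(1)$ back to a line bundle $\mathcal N$ of degree $q+1$.

The $z_i$ are linearly independent over $k$. Otherwise all tangent lines of $X$ would pass through one point, and a smooth curve with this property is a line or a conic [Ha, IV, Theorem 3.9]. So $h^0(\mathcal N)\ge3$, and Step 3 gives $\mathcal N\cong\mathcal O_X(1)$.

Thus $(z_0:z_1:z_2)=(\lambda_0:\lambda_1:\lambda_2)$ for independent linear forms $\lambda_i$. The curve $X$ has equation
$$\sum_j\lambda_j^qX_j=\sum_{i,j}c_{ij}X_i^qX_j=0,$$
where $(c_{ij})$ is invertible. Write $G^{(q)}$ for the entrywise $q$-th power of a matrix $G$. The Lang–Steinberg theorem, applied to the endomorphism $G\mapsto{}^t(G^{(q)})^{-1}$ of $\mathrm{GL}_3$, gives $(c_{ij})={}^tG^{(q)}\,G$ for some $G\in\mathrm{GL}_3(k)$. This change of coordinates turns the equation into $H=0$. ∎

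## 6. Hyperelliptic curves

We prove Theorem C, using the pairing on exact differentials introduced by Raynaud [Ra]. Let $p$ be odd, and let $X$ be given by $y^2=h(x)$ with $h$ squarefree. Let $\iota$ be the hyperelliptic involution.

The regular forms on $X$ are the forms $u(x)\,dx/y$ with $u$ a polynomial of degree less than $g$. They are anti-invariant under $\iota$. Let $A$ be the kernel of $\mathcal C$ on this space. It consists of the exact regular forms and has dimension $a$.

**A nondegenerate form.** The space $K^-=k(x)\,y$ has dimension $p$ over $k(x^p)$. The kernel of $d$ on it is $k(x^p)\,y^p$. So $B=dK^-$ has dimension $p-1$ over $k(x^p)$. We have $A\subset B$, since a primitive $f$ of an anti-invariant form can be replaced by $(f-\iota^*f)/2$.

For $f\in K^-$ and $\omega\in B$, the form $f\omega$ lies in $k(x)\,dx$. Define
$$[df,\omega]=\big(\mathcal C(f\omega)/dx\big)^p\in k(x^p).$$
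This does not depend on the primitive $f$, because $\mathcal C(w^p\omega)=w\,\mathcal C(\omega)=0$ for $w\in K$. It is a $k(x^p)$-bilinear form on $B$. It is nondegenerate: if $\omega\neq0$, then $K^-\omega=k(x)\,dx$ contains $x^{p-1}dx$, which $\mathcal C$ does not kill.

**The space $A$ is totally isotropic.** Let $df,\omega\in A$ with $f\in K^-$, and let $P\in X$. Since $df$ is regular at $P$, all exponents in the polar part of $f$ at $P$ are divisible by $p$. So $f=w^p+f_0$ with $w\in K$ and $f_0\in\mathcal O_P$. Then $\mathcal C(f\omega)=\mathcal C(f_0\omega)$ is regular at $P$.

Thus $\mathcal C(f\omega)$ is regular on $X$ and invariant under $\iota$, and so it is zero. It follows that the $k(x^p)$-span of $A$ has dimension at most $(p-1)/2$.

**Counting degrees.** Let $J\subset\{0,\dots,g-1\}$ be the set of degrees of the nonzero polynomials $u$ with $u\,dx/y\in A$. Then $|J|=a$. Polynomials whose degrees are pairwise incongruent modulo $p$ are linearly independent over $k(x^p)$. So $J$ meets at most $(p-1)/2$ residue classes modulo $p$.

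Among the residue classes, $e$ contain $s+1$ elements of $\{0,\dots,g-1\}$, and the others contain $s$. Therefore
$$a\le\frac{p-1}2\,s+\min\Big(e,\frac{p-1}2\Big).$$
This implies $m=g-a\ge s(p+1)/2$ and $a\le(s+1)(p-1)/2$. Hence
$$g=m+a\le m+\frac{p-1}{p+1}\,m+\frac{p-1}2=\frac{2p}{p+1}\,m+\frac{p-1}2 .$$

**Sharpness.** Take $h(x)=x^{p(2s+1)}-x$. Then $g=ps+(p-1)/2$ and $dx/y=-2\,dy$. For $0\le i\le s$ and $0\le j\le(p-3)/2$, the form
$$x^{pi+j}\,\frac{dx}y=-2\,x^{pi}\big(x^{p(2s+1)}-y^2\big)^j\,dy$$
is regular, since $pi+j\le g-1$. It is a $K^p$-linear combination of the forms $y^l\,dy$ with $0\le l\le p-3$, so it is exact.

Thus $a\ge(s+1)(p-1)/2$. The upper bound forces equality, and then $m=s(p+1)/2$. Both bounds in Theorem C are attained. ∎
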